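# A Constant-Factor Approximation for the General Scheduling Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the general scheduling problem, $1\,|\,r_j,\mathrm{pmtn}\,|\sum f_j(C_j)$, jobs with release times are scheduled preemptively on one machine. Each job pays its own nondecreasing function of its completion time. We give a randomized polynomial-time $O(1)$-approximation. The best previous polynomial-time ratio was $O(\log\log P)$, due to Bansal and Pruhs, where $P$ is the ratio of the largest to the smallest job size. Our algorithm rounds the knapsack-cover relaxation, which therefore has constant integrality gap.

## 1. Introduction

An instance of the *general scheduling problem* (GSP) has $n$ jobs. Job $j$ has a nonnegative integer release time, a positive integer size $p_j$, and a nondecreasing cost function $f_j$ with values in $\mathbb Z_{\ge0}\cup\{\infty\}$, given by a value oracle. We seek a preemptive single-machine schedule minimizing $\sum_j f_j(C_j)$, where $C_j$ is the completion time of $j$. Let $M$ be the largest release time plus $\sum_jp_j$, and let $F$ be the largest finite cost attained up to time $M$.

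### Previous results

Bansal and Pruhs [6] introduced GSP and gave a polynomial-time $O(\log\log P)$-approximation. Better results are known in three settings.

- **Weighted flow time.** Batra, Garg and Kumar [7] gave a constant factor in pseudo-polynomial time, and Feige, Kulkarni and Li [13] made it polynomial. The ratio then fell to $2+\varepsilon$ [17] and to $1+\varepsilon$ [2]. Constant factors are also known for $\ell_p$ norms of flow time [7, 3]. These algorithms rely on costs that grow smoothly with the flow time.
- **Equal release times.** There is a $(4+\varepsilon)$-approximation [12] and a quasi-polynomial approximation scheme [1].
- **Quasi-polynomial time.** Armbruster, Rohwedder and Wiese [4] gave a $(2+\varepsilon)$-approximation for GSP that runs in quasi-polynomial time when job sizes are quasi-polynomially bounded.

The existence of a polynomial-time constant-factor approximation for GSP is stated as open in [4]. As noted there, it was open even for weighted tardiness.

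### Our result

**Theorem 1.** There are an absolute constant $\gamma$ and a randomized algorithm for GSP, with running time polynomial in $n$, $\log M$ and $\log F$, that always returns a feasible schedule and has expected cost at most $\gamma\cdot\mathrm{OPT}$.

In particular, we obtain polynomial-time constant factors for weighted tardiness with release times and for weighted flow time mixed with hard deadlines. Both cases are singled out in [4]. The constant $\gamma$ is large, and we do not optimize it.

### Approach

We begin as in [6, 10], using knapsack-cover inequalities [9] to reduce to a covering problem. In it, every overloaded time interval must be relieved by postponing one large job. The usual tool for such problems is quasi-uniform sampling [18, 11]. It does not give a constant here, because the shallow-cell complexity is superlinear [6, 7].

We use a property that arbitrary geometric instances lack. Postponing one large job *cuts* an interval at some point and settles all subintervals crossing that point. A solution is thus a binary tree of cuts.

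We turn the fractional solution into a multiset of postponements, of total cost $O(k)$ times the LP value. We then grow $k$ trees at once, so that they reserve disjoint postponements. The main step is to show that each tree blocks at most two of the choices for any cut. This fails for certain exceptional choices. We pay for those through a hierarchy of time blocks defined by the *costs* in the LP solution. The cheapest tree gives the schedule.

Charging cheap choices to nearby expensive ones is in the spirit of the smoothing in [7]. Growing many covers greedily resembles the polychromatic colorings of [5]. One step uses min-wise sampling [8].

Besides the ellipsoid method [14], we use two classical facts.

- **Deadline feasibility [16].** A set of deadlines can be met if and only if, for every time interval, the jobs with both release time and deadline in it have total size at most its length. Earliest-deadline-first then meets them.
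- **The $\varepsilon$-net theorem [15].** For fixed $\varepsilon>0$ and fixed dimension there is a constant $m_0$ with the following property. For any finite point set $Q$, with probability at least $1/2$, a set of $m_0$ independent uniform samples from $Q$ meets every axis-parallel box containing at least $\varepsilon|Q|$ points of $Q$.

All constants hidden in $O(\cdot)$ are absolute.

## 2. Reduction to large jobs

### 2.1 The relaxation

Deadline feasibility lets us detect and solve the cases $\mathrm{OPT}\in\{0,\infty\}$. Otherwise $\mathrm{OPT}\ge1$. Replace $f_j$ by $nf_j+1$, rounded up to a power of $16$. This loses a factor of at most $32$ in the ratio.

The *options* of job $j$ are the last times, after its release and at most $M$, at which $f_j$ takes each of its finite values. Binary search finds them. It suffices to choose one option as the deadline of each job.

Let $\tau_0<\dots<\tau_N$ be all the release times and options. **From now on a time is an index in $\{0,\dots,N\}$**, and $r_j$ is the index of the release time of $j$. For deadlines $d_j>r_j$ and times $u\le s\le t$, define

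$$\Delta_d(u,s;t)=\sum_{j:\ u\le r_j<s,\ d_j\le t}p_j-(\tau_s-\tau_u),\qquad e_d(u,t)=\Delta_d(u,t;t).$$

We call $e_d(u,t)$ the *excess*. The deadlines are feasible exactly when every excess is at most $0$. We have $e_d(t,t)=0$, and

$$\Delta_d(u,s;t)=e_d(u,t)-e_d(s,t)\quad\text{is nondecreasing in }t.\tag{1}$$

The LP has a variable $y_{j,C}\ge0$ for each option $C$ of each job $j$, with $\sum_Cy_{j,C}=1$. Put $x_{j,t}=\sum_{C>t}y_{j,C}$. We minimize $\mathrm{cost}(y)=\sum f_j(C)\,y_{j,C}$ subject to

$$\sum_{j:\ r_j\ge u,\ d_j\le t}\min\{p_j,e_d(u,t)\}\,x_{j,t}\ \ge\ e_d(u,t)\tag{2}$$

for all $d,u,t$ with $e_d(u,t)>0$. These inequalities are valid, because among the jobs in the sum, a total size of at least $e_d(u,t)$ must finish after $t$.

Given $y$, let $d_j(y)$ be the least $t>r_j$ with $x_{j,t}\le1/70$. Then

$$\sum_jf_j(d_j(y))\le70\,\mathrm{cost}(y).$$

We need (2) only for $d=d(y)$, and those inequalities can be checked in polynomial time. As in [9], run the ellipsoid method with this check and the constraint $\mathrm{cost}(y)\le\lambda$, for $\lambda=1,2,4,\dots$. Each run either proves infeasibility or finds a point passing the check. We obtain $y$, of cost at most twice the LP optimum, that satisfies (2) for $d=d(y)$. Fix these $y$ and $d$, and drop the subscript $d$.

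### 2.2 Elements

Let $k$ be the number of LP variables. For each option $C>d_j$, create $\lfloor70k\,y_{j,C}\rfloor$ distinct *elements*. Such an element $z$ has

$$r_z=r_j,\qquad p_z=p_j,\qquad d_z=d_j,\qquad C_z=C,\qquad c_z=f_j(C).$$

Buying $z$ costs $c_z$ and raises the deadline of $j$ to at least $C_z$. We call $z$ *alive at $t$* if $d_z\le t<C_z$; this implies $r_z<t$. The set $E$ of elements has polynomial size, and

$$c(E)\le70k\cdot\mathrm{cost}(y).$$

It therefore suffices to make the deadlines feasible at expected cost $O(c(E)/k)$.

An *interval* is a set of times $[u,t]$ with $u<t$. An element $z$ is *valid* for $[u,t]$ if $r_z\ge u$, $z$ is alive at $t$, and $p_z\ge e(u,t)$.

### 2.3 A sampling lemma

A family $\mathcal H$ of subsets of a set $U$ is *sparse* if, for all $S\subseteq U$ and $h\ge1$, there are at most $4|S|h^2$ distinct nonempty sets $H\cap S$ of size at most $h$, with $H\in\mathcal H$. If $U$ is linearly ordered, a *run* of $H$ is a set of $k$ consecutive members of $H$.

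The next lemma is a form of quasi-uniform sampling [18, 11]. We include the proof because we need to hit all runs.

**Lemma 2.** Let $\mathcal H$ be sparse, with $|H|\le60k$ for all $H\in\mathcal H$. In randomized polynomial time we can find $X\subseteq U$ that meets every run of every $H$ and has $\Pr[z\in X]=O(1/k)$ for each $z$.

*Proof.* Put $h_0=60k$, $k_0=k$, and

$$h_{i+1}=\tfrac12(h_i+h_i^{2/3}),\qquad k_{i+1}=\tfrac12(k_i-h_i^{2/3}).$$

Let $m$ be the first index with $h_m\le h_*$, where $h_*$ is a large constant. The $h_i$ decrease geometrically up to index $m$, so $\sum_{i<m}h_i^{-1/3}\le1/240$. Hence $h_0\le2^ih_i\le2h_0$ and $2^ik_i\ge k/2$ for $i\le m$.

Start with $S_0=U$ and $X=\emptyset$. We maintain that $|H\cap S_i|\le h_i$ for all $H$, and that each run either meets $X$ or has at least $k_i$ members in $S_i$.

Consider step $i<m$ and write $h=h_i$. By sparsity, every nonempty $S\subseteq S_i$ has a member lying in at most $4h^3$ distinct sets $H\cap S$. Starting from $S=S_i$, repeatedly remove such a member, and assign to it those at most $4h^3$ sets.

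Give the members of $S_i$ independent uniform signs. Call $z$ *bad* if some consecutive part of a set assigned to $z$ has signed sum exceeding $h^{2/3}$ in absolute value. By Hoeffding's inequality, this has probability at most $8h^5\exp(-h^{1/3}/2)\le h^{-2}$. Add the bad members to $X$, and let $S_{i+1}$ consist of the remaining members with positive sign.

The non-bad members of $H\cap S_i$ all lie in a set assigned to the first of them to be removed. So $|H\cap S_{i+1}|\le h_{i+1}$. If a run $G$ still misses $X$, then $G\cap S_i$ is a consecutive part of a set assigned to its first removed member. So $|G\cap S_{i+1}|\ge k_{i+1}$.

Finally add $S_m$ to $X$. Since $k_m>0$, every run is met. Since $\Pr[z\in S_i]\le2^{-i}\le h_i/h_0$,

$$\Pr[z\in X]\le\sum_{i<m}\frac1{h_0h_i}+\frac{h_*}{h_0}=O(1/k).\qquad∎$$

**Corollary 3.** Let $U\subseteq E$ be linearly ordered, and let each member be *present* on an interval of values of an integer parameter. At expected cost $O(c(U)/k)$ we can buy a subset of $U$ that, for every parameter value, meets every $k$ consecutive present members.

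*Proof.* Restricted to any $S\subseteq U$, the lists of present members arise from the empty list by at most $2|S|$ insertions and deletions. Each operation creates at most $h^2$ new consecutive sets of size at most $h$. So the sets to be met form a sparse family. ∎

### 2.4 Intervals covered by small jobs

**Lemma 4.** At expected cost $O(c(E)/k)$ we can raise the deadlines so that

$$\text{every interval with positive excess has at least }60k\text{ valid elements.}\tag{$*$}$$

*Proof.* For each $i$, order the elements with size in $[2^i,2^{i+1})$ by release time, keeping the elements of each job together. Apply Corollary 3, with "present" meaning alive.

Let $e=e(u,t)>0$ be an excess before this purchase. By (2) and the rounding in Section 2.2,

$$\sum_{z:\ r_z\ge u,\ z\text{ alive at }t}\min\{p_z,e\}\ge69ke.$$

Suppose fewer than $60k$ elements were valid. Then the elements in this sum with $p_z<e$ have total size at least $9ke$. Let $n_i$ count the elements in the sum with size in $[2^i,2^{i+1})$. We get $\sum_{2^i<e}2^in_i\ge4.5ke$.

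These $n_i$ elements contain $\lfloor n_i/k\rfloor$ disjoint runs. A job has at most $k$ elements alive at $t$, so it meets at most two of these runs. Thus the excess falls by at least

$$\sum_{2^i<e}2^i\cdot\frac{n_i/k-1}{2}\ \ge\ 2.25e-e\ \ge\ e.$$

So an interval whose excess remains positive had $60k$ valid elements. None of their jobs was postponed past $t$, since that alone would remove the excess. Hence they are all still valid. ∎

From now on $d$, $d_z$, $\Delta$, $e$ and aliveness refer to the raised deadlines. We discard elements that are never alive.

## 3. Cuts

For $X\subseteq E$, let $\Delta_X$ and $e_X$ denote $\Delta$ and $e$ after buying $X$. We say that $X$ *cuts* $[u,t]$ *at* $s\in(u,t]$ if

$$\Delta_X(v,s;t)\le0\quad\text{for all }v\in[u,s).$$

Call $[u,t]$ *critical* if $e(u,t)>e(s,t)$ for all $s\in(u,t]$. A critical interval has positive excess.

For $r<t$, the *anchor* $\alpha_t(r)$ is the least $s\in(r,t]$ such that $s=t$ or $[s,t]$ is critical. Equivalently, it is the last maximizer of $e(\cdot,t)$ on $(r,t]$. The function $\alpha_t$ is nondecreasing, and it is constant on $[r,\alpha_t(r))$. We write $\alpha_t(z)$ for $\alpha_t(r_z)$. For any time $v$,

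$$\text{all elements with }r_z<v\le\alpha_t(z)\text{ have the same anchor.}\tag{3}$$

**Lemma 5.**

(a) If $X$ cuts $[u,t]$ at $s$, then $X$ and its supersets cut every $[u',t']\subseteq[u,t]$ with $u'<s\le t'$ at $s$.

(b) If $[u,t]$ is not critical, then $\emptyset$ cuts it at $\alpha_t(u)$.

(c) If $[u,t]$ is critical and $z$ is valid for it, then $\{z\}$ cuts it at $\alpha_t(z)$.

*Proof.* Part (a) follows from (1). In (b), the anchor maximizes $e(\cdot,t)$ on all of $[u,t]$.

For (c), let $s=\alpha_t(z)$. If $r_z<v<s$, then $\Delta(v,s;t)\le0$ already. If $u\le v\le r_z$, then $\Delta(v,s;t)\le e(v,t)\le e(u,t)\le p_z$, and buying $z$ subtracts $p_z$. ∎

A *tree* is built from the root $[0,N]$ by repeatedly *splitting* a leaf $[u,t]$ at some $s\in(u,t]$ into the children $[u,s-1]$ and $[s,t]$. It is *complete* when all its leaves are single times.

**Lemma 6.** If $X$ cuts every internal node of a complete tree at its split point, then buying $X$ makes the deadlines feasible.

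*Proof.* For $u<t$, the lowest node containing $[u,t]$ is split at some $s\in(u,t]$. By Lemma 5(a), $e_X(u,t)\le e_X(s,t)$. Induction on $t-u$ gives $e_X(u,t)\le0$. ∎

Fix a strict total order on $E$ that refines size. The words *larger* and *largest* refer to this order. For a critical interval $I=[u,t]$, let $H(I)$ be the $60k$ largest elements with $r_z\ge u$ that are alive at $t$. By $(*)$, all of them are valid. Let $H^+(I)$ be the largest $30k$ of these.

**Lemma 7.** Let $[u_1,t_1]$ and $[u_2,t_2]$ be critical, with $u_1\le u_2<t_1\le t_2$. Suppose $z$ belongs to $H^+$ of both. Then $[u_1,t_2]$ is critical and $z$ is valid for it.

*Proof.* For $s\in(u_1,t_1]$ we have $\Delta(u_1,s;t_2)\ge\Delta(u_1,s;t_1)>0$. For $s\in(t_1,t_2]$ we have

$$\Delta(u_1,s;t_2)=\Delta(u_1,u_2;t_2)+\Delta(u_2,s;t_2)>0.$$

So $[u_1,t_2]$ is critical.

Suppose $p_z<e(u_1,t_2)$. Then the at least $60k$ valid elements $g$ of $[u_1,t_2]$ are all larger than $z$. Fewer than $30k$ of them have $r_g\ge u_2$, and fewer than $30k$ are alive at $t_1$. So one of them has $r_g<u_2$ and $t_1<d_g\le t_2$. But then

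$$e(u_1,t_2)=\Delta(u_1,u_2;t_2)+e(u_2,t_2)\ \ge\ \Delta(u_1,u_2;t_1)+p_g+e(u_2,t_2)\ >\ p_g,$$

which contradicts the validity of $g$. ∎

## 4. Blocks and types of intervals

### 4.1 Blocks

Throughout, $\theta$ denotes a power of $16$. An element $z$ has three *events*, at times $r_z+1$, $d_z$ and $C_z$. For each $\theta$, sort the events of the elements of cost at least $\theta$, with multiplicity, and mark the time of every $k$-th event. Let $w(s)$ be the largest $\theta$ for which $s$ is marked, or $0$ if there is none.

Call $s$ *$\theta$-heavy* if $w(s)\ge\theta$, and let $N_\theta$ be the number of $\theta$-heavy times. Summing geometric series gives

$$W:=\sum_sw(s)\le\sum_\theta\theta\,\frac{3\,|\{z:c_z\ge\theta\}|}{k}=O\!\left(\frac{c(E)}k\right),\qquad\sum_\theta\theta N_\theta=O(W).\tag{4}$$

A *$\theta$-block* is a maximal range of times $[v,v']$ with no $\theta$-heavy time in $(v,v']$. The $\theta$-blocks partition the times, and they refine the blocks of every larger cost.

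Order the times $1,\dots,N$ by nonincreasing $w$, breaking ties arbitrarily. This is the *processing order*. The *pivot* of $[u,t]$ is the first member of $(u,t]$ in this order.

**Lemma 8.**

(a) Fewer than $k$ elements of cost at least $\theta$ are alive at some but not all times of a given $\theta$-block.

(b) If $v$ and $v'$ lie in one $\theta$-block, fewer than $k$ elements of cost at least $\theta$ are released in $[v,v')$.

(c) If $[u,t]$ has pivot $\mu$, fewer than $k$ elements of cost greater than $w(\mu)$ are released in $[u,t)$.

*Proof.* A range containing $k$ events of elements of cost at least $\theta$ contains a $\theta$-heavy time. This gives (a) and (b). For (c), apply (b) with the least $\theta>w(\mu)$. ∎

### 4.2 Four direct types

We give each interval $I=[u,t]$, with pivot $\mu$, the **first** type that applies among the eight types of Sections 4.2–4.4. Six of the types come with a fixed cut point $s(I)$.

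1. **Free.** $I$ is not critical. Put $s(I)=\alpha_t(u)$.
2. **Crowded.** At least $k$ elements of $H(I)$ have the same anchor at $t$. Let $s(I)$ be such an anchor.
3. **Jump.** For some $z\in H(I)$ there are $c_z$-heavy times $h,h'\in(u,t]$ with $h\le\alpha_t(z)\le h'$. Designate such a $z$, and put $s(I)=\alpha_t(z)$.
4. **Spanning.** Some element of $H(I)$, released at or after $\mu$ and of cost $\theta$, is alive throughout the $\theta$-block $\beta$ containing $t$. Designate the largest element $z\in E$ of cost $\theta$ that has $r_z\ge\mu$ and is alive throughout $\beta$. It too lies in $H(I)$. Put $s(I)=\alpha_t(z)$.

If $(u,t]$ contains a $\theta$-heavy time, then $\mu$ is $\theta$-heavy. Hence, when types 1–3 do not apply, every $z\in H(I)$ satisfies

$$\alpha_t(z)\le\mu\ \Longrightarrow\ (u,\alpha_t(z)]\text{ contains no }c_z\text{-heavy time},\tag{5}$$

$$\alpha_t(z)>\mu\ \Longrightarrow\ [\alpha_t(z),t]\text{ contains no }c_z\text{-heavy time}.\tag{6}$$

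### 4.3 Two left types

For an element $z$, consider the critical intervals $[u,t]$ with $z\in H^+([u,t])$ and no $c_z$-heavy time in $(u,\alpha_t(z)]$. If there are any, let $L_z$ be their least left end and $R_z$ their greatest right end, and put $s_z=\alpha_{R_z}(z)$.

Apply Lemmas 7 and 5(c) to two intervals attaining $L_z$ and $R_z$. Both contain $r_z$, so we obtain

$$\{z\}\text{ cuts }[L_z,R_z]\text{ at }s_z,\qquad\text{and }(L_z,s_z]\text{ contains no }c_z\text{-heavy time}.\tag{7}$$

Suppose types 1–4 do not apply to $I=[u,t]$, and at least $5k$ elements of $H^+(I)$ have anchor at most $\mu$. By (5) and Lemma 8(c), the set

$$\Lambda(I)=\{z:\ c_z\le w(\mu),\ \ L_z\le u<s_z,\ \ t\le R_z\}$$

has more than $4k$ members. By (7), each member has $s_z<\mu$ and cuts $I$ at $s_z$. There are two cases.

5. **Left-sampled.** For at least $k$ members $z$ of $\Lambda(I)$, the pivot of $[L_z,R_z]$ is $\mu$.
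6. **Left-greedy.** Otherwise. Then for more than $3k$ members, that pivot precedes $\mu$ in the processing order.

**Lemma 9.** At expected cost $O(c(E)/k)$ we can buy a member of $\Lambda(I)$ for every left-sampled $I$.

*Proof.* Let $E_\mu$ consist of the elements with $c_z\le w(\mu)$ for which $[L_z,R_z]$ has pivot $\mu$. These sets are disjoint. Apply Corollary 3 to each of them, ordered by $R_z$, with $z$ present at $u$ when $L_z\le u<s_z$. For a left-sampled $I=[u,t]$ with pivot $\mu$, the last $k$ members present at $u$ have $R_z\ge t$, and so lie in $\Lambda(I)$. ∎

For a left-sampled $I$, fix such a bought element $z$ and put $s(I)=s_z$.

### 4.4 Two right types

In the remaining case, fewer than $5k$ elements of $H^+(I)$ have anchor at most $\mu$. By (3), and because $I$ is not crowded, fewer than $k$ have $r_z<\mu<\alpha_t(z)$. So

$$V(I)=\{z\in H(I):r_z\ge\mu\}$$

has more than $24k$ members. Let $T(I)$ be its $6k$ largest members. These are the $6k$ largest of *all* elements alive at $t$ with $r_z\ge\mu$.

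A *piece* is a pair $(z,\beta)$, where $\beta$ is a $c_z$-block in which $z$ is alive at some but not all times. Its *span* is the range of times in $\beta$ at which $z$ is alive. A piece inherits the release time, size and cost of $z$. **Each element has at most two pieces.** Since $I$ is not spanning, each $z\in V(I)$ has a piece whose span contains $t$. We call it the *piece of $z$ at $t$*.

Let $\theta^*$ be the $15k$-th highest cost in $V(I)$, counted with multiplicity. The *witnesses* of $I$ are the members of $V(I)$ of cost at least $\theta^*$. There are at least $15k$ of them. There are fewer than $16k$, because by Lemma 8(a) fewer than $k$ have cost exactly $\theta^*$.

The *candidates* of $I$ are the members of $T(I)$ that are not witnesses. Every candidate is cheaper than every witness. By Lemma 8(c), every candidate has cost at most $w(\mu)$.

7. **Right-sampled.** $I$ has fewer than $3k$ candidates.
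8. **Right-greedy.** $I$ has at least $3k$ candidates.

**Lemma 10.** At expected cost $O(c(E)/k)$ we can buy, for every right-sampled interval, a valid element released at or after its pivot.

*Proof.* Let $I=[u,t]$ be right-sampled, with pivot $\mu$. Let $D(I)$ consist of the non-witnesses in $V(I)\setminus T(I)$. Then $|D(I)|>2k$. Let $z_0$ be a member of $D(I)$ with the earliest release time. Let $A(I)$ be the set of witnesses in $T(I)$ released strictly before $r_{z_0}$.

More than $3k$ members of $T(I)$ are witnesses. Fewer than $k$ of these are released in $[r_{z_0},\alpha_t(z_0))$, because $I$ is not crowded. Fewer than $k$ are released in $[\alpha_t(z_0),t)$, by (6) and Lemma 8(b). Hence $|A(I)|>k$.

Choose one uniformly random permutation of $E$, and let the *root* of $I$ be the first member of $A(I)$. For $g\in E$, let $U_g$ be the union of the sets $D(I)$ over the intervals $I$ with root $g$. All members of $U_g$ are released after $r_g$.

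Apply Corollary 3 to each $U_g$, in the size order, with "present" meaning alive. Suppose $I=[u,t]$ has root $g$. Since $D(I)\subseteq U_g$ and $r_g\ge\mu$, the $k$ largest members of $U_g$ alive at $t$ are valid for $I$ and released after $\mu$. One of them is bought.

To bound the cost, we show that each element lies in $O(1)$ sets $U_g$ in expectation. Fix a piece $(z,\beta)$. Let $Q$ be the union of the sets $A(I)$ over all $I$ that have $z\in D(I)$ and right end in $\beta$. Every member of $Q$ is larger than $z$, more expensive than $z$, and alive somewhere in $\beta$.

By Lemma 8(a), fewer than $k$ members of $Q$ fail to be alive throughout $\beta$. Among the others, take one with the earliest release time, and say it lies in $A(I)$ for such an interval $I=[u,t]$. All these others are then released at or after $u$, alive at $t$, and larger than $z\in H(I)$. So they lie in $H(I)$. Thus $|Q|\le61k$.

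Each set $A(I)$ forming $Q$ therefore contains at least a $1/61$ fraction of $Q$. It is also the intersection of $Q$ with a box in the five coordinates $r$, $d$, $C$, $c$ and size rank.

The random order on $Q$ is distributed as the order of first appearance in a sequence of independent uniform samples. By the $\varepsilon$-net theorem, the shortest prefix meeting all these sets $A(I)$ has expected length at most $2m_0$. All their roots lie in this prefix. Since $z$ has at most two pieces, the claim follows. ∎

For a right-sampled $I=[u,t]$, fix such a bought element $z$ and put $s(I)=\alpha_t(z)$.

## 5. Growing $k$ trees

Say that an interval with pivot $\mu$ is *left* if it is left-greedy or has $s(I)\le\mu$. Otherwise it is *right*. An interval whose right end equals its pivot is always left.

First make the purchases of Lemmas 9 and 10, which all trees share. Start $k$ trees, each with the single leaf $[0,N]$.

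Take the times $\mu$ in processing order, and for each $\mu$ take the trees in turn. If $\mu$ is not yet a split point of the current tree, perform a *round* on the leaf $[a,b]$ with $a<\mu\le b$. The round makes $\mu$ a split point. All previously processed times are already split points, so $\mu$ is the pivot of $[a,b]$.

Trees may *reserve* elements for left-greedy cuts and pieces for right-greedy cuts. The two kinds of reservation are independent of each other. A round has four steps.

**Step 1: walk.** Start at $[a,b]$. From $[u,t]$, move to $[u+1,t]$ if it is left, and to $[u,t-1]$ if it is right. Stop when $u=\mu$. The intervals met before stopping are called *visited*. They all satisfy $u<\mu\le t$ and have pivot $\mu$.

**Step 2: select pieces.** For each visited right-greedy $I=[u,t]$, choose a candidate whose piece at $t$ is not reserved by any tree. Call this piece $\pi(I)$, and call its cost the *class* of $I$.

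One of these pieces *covers* a visited right-greedy interval $[u,t]$ if its span contains $t$ and its size is at least $e(u,t)$. Its element is then valid for $[u,t]$. In particular, $\pi(I)$ covers $I$.

Go through the classes $\theta$ in decreasing order. Let $\mathcal U_\theta$ be the set of intervals of class $\theta$ not covered by the pieces selected so far. *Select* an inclusion-minimal subset of $\{\pi(I):I\in\mathcal U_\theta\}$ that covers $\mathcal U_\theta$.

**Step 3: split.** While some leaf $J$ contains both $\mu-1$ and $\mu$, let its *guide* $I=[u,t]$ be the last visited interval containing $J$. Split $J$ as follows.

- If $I$ is left-greedy, consider the elements that no tree has reserved and that satisfy
$$c_z\le w(\mu),\qquad L_z\le u<s_z,\qquad R_z\ge b.\tag{8}$$
Buy one with maximum $s_z$, and split at $s_z$. If $L_z>a$, reserve $z$ permanently.
- If $I$ is right-greedy, take a selected piece $(z,\beta)$ covering $I$, and split at $\alpha_t(z)$. Buy this piece, meaning its element, unless it was already bought in this round.
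- Otherwise split at $s(I)$. If $I$ is a jump or spanning interval, buy its designated element.

**Step 4: update the reservations of pieces.** Reserve each piece bought in this round, unless its span contains an endpoint of the span of a more expensive piece bought in this round. Then cancel every reservation of this tree, old or new, on a piece with release time at least $\mu$, cost at most $w(\mu)$, and $b$ in its span.

The splits in Step 3 are legal. The move after $I$ in the walk leaves an interval that does not contain $J$. So if $I$ is left, $I$ and $J$ have the same left end, and the split point lies in $(u,\mu]$. If $I$ is right, they have the same right end, and the split point lies in $(\mu,t]$.

By Lemma 5 and (7), the purchases cut every internal node at its split point, except for nodes with a crowded guide. Section 7 treats those nodes.

## 6. Analysis of the trees

We show that the required unreserved choices always exist, and that the purchases of all $k$ trees together cost $O(c(E))$.

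### 6.1 Jump and spanning cuts

**Lemma 11.** In each tree, the set of elements bought for jump and spanning guides costs $O(W)$.

*Proof.* Suppose $J=[u,t]$ is split at $s$ by a jump element of cost $\theta$. Then $(u,t]$ contains $\theta$-heavy times $h\le s\le h'$. One of them is the pivot, and the other lies on the side where $J$ and its guide share an end.

So either $s$ is $\theta$-heavy, or $s$ lies strictly between two consecutive $\theta$-heavy times in $(u,t]$. The split separates those two times, so each such pair is used by at most one node. Hence there are at most $2N_\theta$ jump purchases of cost $\theta$.

A spanning purchase is determined by the round, its cost $\theta$, and the block $\beta$. The element is released at or after $\mu$ and is alive at $\min\beta$, so $\min\beta>\mu$. Thus $\min\beta$ is $\theta$-heavy, and $\theta\le w(\mu)$. By (6), the split point lies in $(\min\beta,\max\beta]$.

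In a round, the purchases with $b\in\beta$ include at most one element of each cost, so they cost $O(w(\mu))$. If $b\notin\beta$, then $\beta\subseteq[a,b]$, so the block was unsplit before this round and is split during it. This happens at most once per block, hence at most $N_\theta$ times for cost $\theta$. Now apply (4). ∎

### 6.2 Left-greedy cuts

**Lemma 12.** An unreserved element satisfying (8) always exists. The left-greedy purchases of all trees cost $O(c(E))$.

*Proof.* Consider a left-greedy guide $I$ with left end $u$, in a round with pivot $\mu$ and leaf $[a,b]$. For more than $3k$ members $z$ of $\Lambda(I)$, the pivot of $[L_z,R_z]$ precedes $\mu$. That pivot is $c_z$-heavy, so by (7) it is greater than $s_z$, and $s_z>u$. It does not lie in $(a,b]$, so $R_z>b$. Thus more than $3k$ elements satisfy (8). We show that each tree has reserved at most two of them.

Suppose one tree reserved two of them, $g$ and $z$, in different rounds. Say $z$ was reserved later, in a round with pivot $\mu'$ and leaf $[a',b']$. Then $a'<L_z\le u<s_g$. Since $s_g$ was already a split point, $s_g>b'$. Therefore

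$$L_g\le u<s_z<\mu'\le b'<s_g.$$

But $w(\mu')\ge w(\mu)\ge c_g$, which contradicts (7) for $g$.

Suppose instead that one round reserved three of them, $z_1,z_2,z_3$, in this order. Let their guides have left ends $u_1,u_2,u_3$. Then

$$L_{z_3}\le u<s_{z_1}\le u_2<s_{z_2}\le u_3<s_{z_3}.$$

So $z_3$ was eligible when $z_2$ was chosen and had a greater split point, a contradiction. At most $2k$ of the elements satisfying (8) are therefore reserved, which proves existence.

The reserved elements are distinct, so they cost at most $c(E)$ in total. An unreserved purchase has $L_z\le a$. It must be the first left-greedy purchase of its round, since it would have been eligible and preferred at any earlier one. So unreserved purchases cost at most $w(\mu)$ per round, and at most $kW=O(c(E))$ in total. ∎

### 6.3 Right-greedy cuts

The next lemma lets us compare pieces by their spans alone.

**Lemma 13.** Let $I_0,I,I'$ be right-greedy intervals with right ends $t_0,t,t'$. Let $I_0$ and $I$ have pivot $\mu$, and let $I'$ have pivot $\mu'\ge\mu$. Suppose that

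- $z$ is a candidate of both $I_0$ and $I'$, and $t_0,t'$ lie in one $c_z$-block;
- $I$ has a candidate of cost $\theta\le c_z$, and $t,t'$ lie in one $\theta$-block.

Then $p_z$ is at least the excess of $I$.

*Proof.* We have $w(\mu')\ge c_z\ge\theta$ and $t'\ge\mu'$, so $t\ge\mu'$. Also $t_0,t,t'$ all lie in one $c_z$-block.

Suppose the conclusion fails. Then every witness $g$ of $I$ is larger than $z$. We count the witnesses in three groups.

*Witnesses with $r_g\ge\mu'$.* They cost more than $\theta$, so by Lemma 8(a) fewer than $k$ of them are not alive at $t'$. Fewer than $6k$ are alive at $t'$, because $z\in T(I')$.

*Witnesses with $r_g<\mu'\le\alpha_t(g)$.* They share an anchor by (3), so there are fewer than $k$.

*Witnesses with $\alpha_t(g)<\mu'$.* By (6), $\mu'$ is not $c_g$-heavy, so $c_g>w(\mu')\ge c_z$. By Lemma 8(a), fewer than $k$ of them are not alive at $t_0$. Fewer than $6k$ are alive at $t_0$, because $r_g\ge\mu$ and $z\in T(I_0)$.

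So $I$ has fewer than $15k$ witnesses, a contradiction. ∎

**Lemma 14.** Among the pieces of a given cost selected in one round, at most two have any given time in their spans.

*Proof.* Apply Lemma 13 with $I'=I_0$. It shows that a piece $\pi(I_0)$ of cost $\theta$ covers every interval of class $\theta$ whose right end lies in its span. Among three spans with a common point, one is contained in the union of the other two. This would contradict minimality in Step 2. ∎

**Lemma 15.** Consider a moment between rounds while $\mu'$ is being processed. Let $v\ge\mu'$ be such that $(\mu',v]$ contains no time preceding $\mu'$ in the processing order. Consider the current reservations of one tree on pieces with release time at least $\mu'$, cost at most $w(\mu')$, and $v$ in the span. These reservations were all made in a single round, whose pivot is at most $\mu'$.

*Proof.* If such a piece of an element $z$ was reserved in a round with pivot $\mu$, then $\mu\le r_z<v$. By the assumption on $v$, it follows that $\mu\le\mu'$.

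Suppose $\pi$ and $\pi'$ were reserved in different rounds. Say $\pi'$ was reserved later, in a round with pivot $\mu$ and leaf $[a,b]$. The span of $\pi'$ contains a time that is at most $b$. It does not contain $b$, since otherwise Step 4 would have cancelled the reservation. Hence $v<b$.

The piece $\pi$ had earlier been used for a split at some point $s$. Its span contains the right end $t\ge s$ of the guide of that split. The point $s$ exceeds the release time of $\pi$, so $s>\mu'\ge\mu>a$. Since $[a,b]$ was a leaf, $s>b$.

Thus $v<b<t$, and $b$ lies in the span of $\pi$. Also, $\pi$ has release time at least $\mu$ and cost at most $w(\mu')\le w(\mu)$. So the later round cancelled the reservation of $\pi$, a contradiction. ∎

**Lemma 16.** Step 2 always finds an unreserved piece. The right-greedy purchases of all trees cost $O(c(E))$.

*Proof.* Let $I'$ be a visited right-greedy interval with pivot $\mu'$ and right end $t'$. Its candidates give at least $3k$ pieces at $t'$. We show that each tree has reserved at most two of them.

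By Lemma 15 with $v=t'$, those reserved by one tree come from a single round, with pivot $\mu\le\mu'$. By Lemma 14, it suffices to show that they all have the same cost.

Suppose $\pi_1$ is more expensive than $\pi_2$, and let $\theta$ be the cost of $\pi_2$. Both spans contain $t'$. Since $\pi_2$ was reserved, its span contains no endpoint of the span of $\pi_1$. So it lies inside the span of $\pi_1$.

In that round, $\pi_1=\pi(I_0)$ for some $I_0$, and $\pi_2=\pi(I)$ for some $I\in\mathcal U_\theta$. The right end of $I$ lies in both spans. Lemma 13 applies to $I_0,I,I'$ and shows that $\pi_1$ covers $I$. But $\pi_1$ was selected before class $\theta$ was handled, which contradicts $I\in\mathcal U_\theta$. This proves existence.

Let $Z$ be the total cost of the pieces bought, summed over all rounds of all trees. Each purchase is of one of three kinds.

*Never reserved.* Charge the purchase to a more expensive piece bought in the same round that has a span endpoint in its span. By Lemma 14, a piece of cost $\theta$ is charged at most $2\cdot2\cdot(\theta/16+\theta/16^2+\cdots)=4\theta/15$. These purchases cost at most $4Z/15$.

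*Reserved and later cancelled.* Consider the cancellations in a round with pivot $\mu$. By Lemma 15 with $v=b$, the old reservations cancelled all come from one round. By Lemma 14, at most two old and two new reservations of each cost $\theta\le w(\mu)$ are cancelled. These purchases cost $O(kW)$ in total.

*Reserved at the end.* These pieces are distinct, and each element has at most two pieces. They cost at most $2c(E)$.

Hence $Z\le\frac4{15}Z+O(kW)+2c(E)$, and (4) gives $Z=O(c(E))$. ∎

## 7. Completing the proof

By Lemmas 11, 12 and 16, the algorithm builds $k$ complete trees whose purchases cost $O(c(E))$ in total. Keep only the cheapest tree. Its purchases cost $O(c(E)/k)$.

**Lemma 17.** At expected cost $O(c(E)/k)$ we can cut every node of this tree that has a crowded guide at its split point.

*Proof.* For an internal node $J$, let $t(J)$ be the right end of its guide. These times do not increase down the tree. Within a round, the guides follow the walk. In a later round, they lie inside the leaf on which that round started.

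Let $\ell(J)$ be the list of elements released in $J$ and alive at $t(J)$, from largest to smallest. If $J$ has a crowded guide $I$, put

$$H_J=\{z\in H(I):r_z\in J\}.$$

This set is a prefix of $\ell(J)$, of size at most $60k$.

We claim that the sets $H_J$ form a sparse family. Fix $S\subseteq E$. Suppose $S\cap\ell(J)$ is nonempty and differs from the corresponding set at the parent of $J$. Then one of two things happened.

- Both children of the parent contain release times of members of $S$. This accounts for at most $2|S|-2$ nodes $J$.
- A member of $S$ released in $J$ changed its aliveness between the two nodes. By the monotonicity of $t(\cdot)$, this happens at most twice per member.

So there are at most $4|S|$ distinct nonempty lists $S\cap\ell(J)$. Each has at most $h$ nonempty prefixes of size at most $h$, which proves the claim.

Apply Lemma 2 to this family, with the elements ordered by release time, and buy the resulting set.

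Let $J$ have left end $u$, a crowded guide $I$, and split point $s$. Let $G$ be the set of members of $H(I)$ with anchor $s$ at time $t(J)$, so $|G|\ge k$.

If some member of $G$ is released before $u$, then $[u,t(J)]$ is not critical and $\alpha_{t(J)}(u)=s$. By Lemma 5(a,b), $J$ is already cut at $s$.

Otherwise $G$ is a consecutive part of $H_J$, so it contains a run. We have bought a member of $G$, and it cuts $J$ at $s$ by Lemma 5(a,c). ∎

*Proof of Theorem 1.* Buy the sets from Lemmas 4, 9, 10 and 17, together with the purchases of the chosen tree. Every internal node of that tree is cut at its split point. By Lemma 6 the resulting deadlines are feasible, and earliest-deadline-first meets them. The expected cost is at most

$$70\,\mathrm{cost}(y)+O(c(E)/k)=O(\mathrm{cost}(y)).$$

By Section 2.1, this gives an $O(1)$-approximation for the original costs.

The numbers $k$, $N$ and $|E|\le70kn$ are polynomial in $n$ and $\log F$. There are $O(N^2)$ intervals and at most $kN$ rounds, and all numbers involved have polynomial bit length. So the algorithm runs in polynomial time. ∎

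The rounding applies to every feasible $y$, so the relaxation of Section 2.1 has constant integrality gap.

The proof uses the monotonicity (1) of scheduling demands. It does not apply to the abstract covering problems of [6, 7] with arbitrary demands. Whether GSP has a polynomial-time approximation scheme remains open.
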